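\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Pf}{\noindent{\it Proof}}
\newcommand{\ed}{\qed\vspace{3mm}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
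\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\hh}{\hat{h}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title[Essential minimum and canonical degree]{Essential minimum and canonical degree
of subvarieties of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an effective form of the Bogomolov conjecture in which the complexity of a subvariety
$V$ of a polarized abelian variety over $\Qb$ is measured by the canonical class of its
desingularization. The essential minimum of $V$ is bounded below by an explicit multiple of the
ratio of the degree of $V$ to its canonical degree, times the variance of the Gauss map of $V$.
The dependence on both quantities is optimal. For a curve the bound involves only the geometric
genus and two intersection numbers, and it can grow linearly with the degree. For curves in their
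Jacobians we obtain an absolute constant: we show that the Zhang--Kawazumi invariant of a Riemann
surface of genus $g\ge 2$ is at least $(g-1)/2$, and deduce that a curve of any genus $g\ge 2$ has
only finitely many points of N\'eron--Tate height less than $1/80$.
\end{abstract}
\maketitle

\bigskip

\centerline{\sc Introduction}

\medskip

Let $A$ be an abelian variety over $\Qb$ with an ample class $L$, and let $V\subset A$ be a
subvariety of dimension $d\ge 1$. The {\it essential minimum} $\mu_L(V)$ is the infimum of the
numbers $r$ such that the points of N\'eron--Tate height $\hh_L\le r$ are Zariski dense in $V$.
By the theorem of Ullmo \cite{Ullmo} and Zhang \cite{Zhang-eq}, conjectured by Bogomolov,
$\mu_L(V)>0$ if $V$ is not a translate of an abelian subvariety. The effective Bogomolov problem
asks for an explicit lower bound in terms of the geometry of $V$.

For general subvarieties this problem has been studied in terms of the degree. David and Philippon
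\cite{DP} gave bounds that are inverse polynomial in the degree, and Galateau \cite{Gal} reached
the best exponent, up to logarithms, under a hypothesis on primes of ordinary reduction.
The uniform results of K\"uhne \cite{Kuhne} and Gao, Ge and K\"uhne \cite{GGK} have constants
depending on the dimension and on the degree. The degree alone cannot give the right order of
$\mu_L(V)$. Indeed, if the stabilizer of $V$ is trivial then both $[n]V$ and $[n]^{-1}V$ have large
degree, whereas the essential minimum gets multiplied by $n^2$ in the first case and by $n^{-2}$ in
the second. Bounds in terms of intrinsic invariants are available for a curve embedded in its own
Jacobian (see \cite{Zhang-adm,Wilms,Yuan}). The best explicit one that we know of is due to Yu,
Yuan and Zhou \cite{YYZ}. It has order $g^{-2/3}$ in the genus $g$, which leaves open whether the
gap can shrink to zero as $g$ grows. For the related problem of counting torsion points on curves
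of bounded geometric genus and large degree see \cite{DZ}.

In this paper we give an intrinsic bound for all subvarieties. Let $X\to V$ be a resolution of
singularities, and let $q$ be the dimension of the abelian subvariety generated by $V-V$ (so $q$ is
at most the irregularity of $X$). Our main result (see Theorem \ref{main-thm}) is the inequality
$$\mu_L(V)\ge \frac{v_L(V)}{2^{24}d^7q^4}\cdot\frac{(L^d\cdot X)}{(K_X\cdot L^{d-1})}.$$
Here $v_L(V)$ is the variance of the Gauss map of $V$ (see Def.\ \ref{var-defi}). This is a rational
number determined by the numerical class of $V$. It vanishes exactly when $V$ is a translate of
an abelian subvariety, and it equals $d(1-d/\dim A)$ if $A$ has Picard number one. The two sides of
the inequality change by the same factor when $V$ is replaced by $[n]V$ or by a component of
$[n]^{-1}V$, and $v_L(V)$ cannot be replaced by a smaller power (see Ex.\ \ref{sharp-ex}).

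For a curve $C$ of geometric genus $g_C$ in an abelian variety of dimension $g\ge 2$ and Picard
number one we get
$$(L\cdot C)\le 9216\, g^4\,(g_C-1)\,\mu_L(C).$$
Thus, although $A$ contains curves of fixed genus and arbitrarily large degree, the curves with
infinitely many points of height at most $r$ satisfy a linear inequality between degree and genus,
as they would on an algebraically hyperbolic variety (see Cor.\ \ref{hyp-cor}).

For a curve of genus $g\ge 2$ in its Jacobian the ratio of the degree to $2g-2$ lies between $1/2$
and $1$, and here we are able to remove the dependence on $q$. We prove that the invariant
$\varphi$ of Zhang and Kawazumi satisfies
$$\varphi\ge\frac{g-1}{2}$$
for every compact Riemann surface of genus $g$ (see Thm.\ \ref{phi-thm}). The lower bound of
\cite{YYZ} has order $g^{1/3}$, and the linear order is the true one. It follows that the essential
minimum with respect to the theta divisor is at least $1/80$ for all curves of all genera $g\ge 2$
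(see Thm.\ \ref{jac-thm}). We do not know whether the dependence on $q$ can be removed in general.
Also, our results concern the size of the gap only, and do not bound the number of points below it.

As in \cite{Ullmo} and \cite{Zhang-eq}, we compare the measures to which small points on a power of
$V$ equidistribute for different polarizations (see \cite{SUZ}). We use a pencil of polarizations on
$V\times V$, and we test the measures against a single function, the scalar product of the
orthogonal projections onto two tangent spaces. This function is pulled back from a product of
Grassmannians, so its energy is bounded by an intersection number with $K_X$, whatever the
singularities of $V$. Test functions of this kind go back to the eigenvalue estimates of Yang and
Yau \cite{YY} and of Bourguignon, Li and Yau \cite{BLY}.

The plan of the paper is the following. In Section \ref{prelim-sec} we define the variance of the
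Gauss map, prove an energy estimate on compact K\"ahler manifolds, and recall Zhang's inequalities.
In Section \ref{main-sec} we prove the main theorem, first with the fourth power of the variance and
then with the first, and discuss its sharpness. Section \ref{jac-sec} deals with curves in their
Jacobians.

\medskip

\noindent
{\it Notations and conventions}. Varieties are irreducible and heights are absolute logarithmic.
A {\it coset} is a translate of an abelian subvariety. For $N\in\NS(A)_\Q$ we denote by $\hh_N$ the
N\'eron--Tate height of a symmetric representative of $N$. It is linear in $N$, and nonnegative if
$N$ is nef. Pull-backs of classes and forms are often denoted by the same letter.
We set $d^c=\frac{i}{2\pi}(\ov\partial-\partial)$, so that $dd^c\log|z|$ is the Dirac mass at $0$ and
$du\wedge d^cu=\frac{i}{\pi}\partial u\wedge\ov\partial u$. For an operator $a$ on a hermitian space we
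write $\|a\|^2=\tr(a^*a)$.

\section{Preliminaries}\label{prelim-sec}

We fix an abelian variety $A$ of dimension $g$ over $\Qb$, an ample class $L\in\NS(A)_\Q$ and a
subvariety $V\subset A$ of dimension $d\ge 1$. As above, $q$ is the dimension of the abelian
subvariety generated by $V-V$.

\subsection{The Gauss map and its variance}\label{gauss-sec}

Let us choose a projective resolution $X\to V$ on which the Gauss map $x\mapsto T_xV$ becomes a
morphism $\gamma:X\to\Gr(d,\Lie A)$, and let $G$ be the pull-back of the Pl\"ucker line bundle. Set
$$\ka_L(V)=\frac{(K_X\cdot L^{d-1})}{(L^d\cdot X)},\qquad
\ka^0_L(V)=\frac{(G\cdot L^{d-1})}{(L^d\cdot X)}.$$
These numbers do not depend on $X$, since a divisor contracted in $V$ has zero intersection with
$L^{d-1}$. The line bundle $G$ is the image of $\bigwedge^d(\Lie A)^*\otimes\OO_X\to K_X$, so $K_X-G$
is effective and
\begin{equation}\label{kappa-eq}
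0\le\ka^0_L(V)\le\ka_L(V).
\end{equation}
If $\gamma$ is not constant then a general member of $|G|$ is nonzero and has no contracted
components, so in this case $\ka^0_L(V)>0$.

Now fix an embedding $\si:\Qb\to\C$ and write $A_\si=W/\Lambda$. Let $\om$ be the translation
invariant form representing $L$. We equip $W$ with the hermitian metric such that
$\lan w,w\ran=\om(w,iw)$. For a hermitian operator $a$ on $W$ let $\om_a$ be the invariant
$(1,1)$-form with $\om_a(w,iw)=\lan aw,w\ran$. For $x\in X_\si$ we denote by $\Pi_x$ the orthogonal
projection of $W$ onto $\gamma(x)$. Consider the probability measure and the operator
$$\nu=\frac{\om^d}{(L^d\cdot X)},\qquad e=\int_{X_\si}\Pi_x\,d\nu(x).$$
The operator $e$ is hermitian, and its eigenvalues $1\ge\la_1\ge\ldots\ge\la_g\ge 0$ add up to $d$.
Up to a scalar it is the endomorphism attached by Matsusaka \cite{Mat} to the divisor $L$ and the
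$1$-cycle $L^{d-1}\cdot V$.

\begin{defi}\label{var-defi}
The {\it variance} of the Gauss map of $V$ is
$$v_L(V)=\int_{X_\si}\|\Pi_x-e\|^2d\nu(x)=d-\tr(e^2)=\sum_{i=1}^g\la_i(1-\la_i).$$
\end{defi}

\begin{lem}\label{e-lem}
(i) For every hermitian operator $a$ on $W$ one has
\begin{equation}\label{trace-eq}
d\int_{X_\si}\om_a\wedge\om^{d-1}=\tr(ae)\cdot(L^d\cdot X).
\end{equation}

\noindent
(ii) The operator $e$ comes from an element of $\End(A)_\Q$, invariant under the Rosati involution
of $L$. This element and the numbers $\la_i$ depend only on $L$ and on the numerical class of $V$,
and not on $\si$. If $A$ has Picard number one then $e=d/g$.

\noindent
(iii) Set $\tau=\la_{d+1}+\ldots+\la_g$. Then $\tau\le v_L(V)\le 2\tau$.

\noindent
(iv) One has $v_L(V)=0$ if and only if $\gamma$ is constant, if and only if $V$ is a coset.
\end{lem}

\Pf . (i) Let $x$ be a point where $X_\si\to A_\si$ is an immersion, and let $w_1,\ldots,w_d$ be an
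orthonormal basis of $\gamma(x)$. For every real $2$-form $\beta$ on $W$ we have at $x$
\begin{equation}\label{wirt-eq}
d\cdot\beta\wedge\om^{d-1}=\Bigl(\sum_j\beta(w_j,iw_j)\Bigr)\om^d.
\end{equation}
For $\beta=\om_a$ the sum equals $\tr(a\Pi_x)$, and it remains to integrate.

\noindent
(ii) By \eqref{wirt-eq}, the bivector $\int\sum_jw_j\wedge iw_j\,d\nu\in\bigwedge^2_\R W$ is the
homology class of $L^{d-1}\cdot V$ multiplied by $d/(L^d\cdot X)$. Hence, it is rational. Its
contraction with the rational form $\om$ is $e$, because
$$\Pi_xw=\sum_j\bigl(\om(w,iw_j)\,w_j-\om(w,w_j)\,iw_j\bigr).$$
Thus, the $\C$-linear operator $e$ preserves $\Lambda_\Q$, so $e\in\End(A_\si)_\Q=\End(A)_\Q$. It is
Rosati invariant since it is hermitian. The Rosati invariant elements $a\in\End(A)_\Q$ correspond to
the classes $[\om_a]\in\NS(A)_\Q$. For such $a$ the number $2\tr(ae)$ is the trace of $ae$ in
$\End(A)_\Q$, and \eqref{trace-eq} expresses it through intersection numbers. The trace form is
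positive definite on Rosati invariant elements, so this determines $e$. The characteristic polynomial
of $e\in\End(A)_\Q$ is $\prod_i(z-\la_i)^2$. Finally, if the Picard number is one then $e$ is a
scalar, and its trace on $W$ is $d$.

\noindent
(iii) We have $\tau=\sum_{i\le d}(1-\la_i)$, which gives the upper bound. For the lower bound we can
assume that $d<g$. Then
$$v_L(V)\ge\la_d\sum_{i\le d}(1-\la_i)+(1-\la_{d+1})\sum_{i>d}\la_i=(1+\la_d-\la_{d+1})\tau\ge\tau.$$

\noindent
(iv) The first equivalence is clear, and the Gauss map of a coset is constant. Conversely, suppose that
$\gamma$ has the constant value $U$. Then near a smooth point $V_\si$ is an open piece of a translate
of $U$. Hence, $V_\si+u=V_\si$ for all small $u\in U$, and the stabilizer of $V$ has dimension $d$.
\ed

\subsection{The test function}\label{test-sec}

We keep the embedding $\si$. Let $\eta$ be the pull-back to $X_\si$ of the Fubini--Study form of
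$\Gr(d,W)$. It is a smooth semipositive form representing $G$. On $X_\si\times X_\si$ we consider the
smooth function and the closed semipositive form
$$F(x,y)=\tr(\Pi_x\Pi_y),\qquad T=d\cdot(p_1^*\eta+p_2^*\eta).$$
Note that $0\le F\le d$, and that the mean value of $F$ with respect to $\nu\otimes\nu$ is $\tr(e^2)$.

\begin{lem}\label{test-lem}
(i) Let $a$ run through an orthonormal basis of the space of hermitian operators on $W$, and set
$f_a(x)=\tr(a\Pi_x)$. Then $\sum_adf_a\wedge d^cf_a=2\eta$.

\noindent
(ii) One has $dF\wedge d^cF\le T$.

\noindent
(iii) One has
$$\iint\bigl(F-\tr(e^2)\bigr)^2d\nu\,d\nu\ge\frac{v_L(V)^2}{q^2}.$$
\end{lem}

\Pf . It is enough to check (i) and (ii) on the Grassmannian. Near a subspace $U$ we use the graph
coordinate $Z\in\Hom(U,U^\perp)$. Then
$$\Pi=\left(\begin{matrix}1&Z^*\\ Z&0\end{matrix}\right)+O(\|Z\|^2),$$
and the Fubini--Study form $\frac{i}{2\pi}\partial\ov\partial\log\det(1+Z^*Z)$ equals
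$\frac{i}{2\pi}\sum dZ_{jk}\wedge d\ov Z_{jk}$ at $Z=0$.

\noindent
(i) At $Z=0$ we have $\partial f_a=\tr(a\,dZ)$. The operators $a$ form a unitary basis of $\End(W)$,
so $\sum_a|\tr(a\xi)|^2=\|\xi\|^2$ for every $\xi$. This gives the assertion.

\noindent
(ii) The value of $\partial F$ on a tangent vector $(\xi,\xi')$ at $(x,y)$ is
$$\tr\bigl(\xi\,\Pi_x\Pi_y(1-\Pi_x)\bigr)+\tr\bigl(\xi'\,\Pi_y\Pi_x(1-\Pi_y)\bigr).$$
Let $c_1,\ldots,c_d\in[0,1]$ be the eigenvalues of $\Pi_x\Pi_y\Pi_x$ on $\gamma(x)$. Then
$$\|\Pi_x\Pi_y(1-\Pi_x)\|^2=\sum_jc_j(1-c_j)\le\frac d4,$$
and the same holds with $x$ and $y$ interchanged. Hence,
$|\partial F(\xi,\xi')|^2\le\frac d2(\|\xi\|^2+\|\xi'\|^2)$, as required.

\noindent
(iii) Set $\Phi_x=\Pi_x-e$. Then
$$F(x,y)-\tr(e^2)=\tr(\Phi_x\Phi_y)+\tr(\Phi_xe)+\tr(e\Phi_y).$$
Since $\int\Phi_xd\nu=0$, the three summands are pairwise orthogonal in $L^2(\nu\otimes\nu)$. The
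squared norm of the first one is $\tr(S^2)$, where $S$ is the symmetric operator
$$S(a)=\int\tr(a\Phi_x)\,\Phi_x\,d\nu(x)$$
on the euclidean space of hermitian operators. We have $\tr S=v_L(V)$. All the subspaces $\gamma(x)$
lie in one subspace of dimension $q$, so the rank of $S$ is at most $q^2$. Therefore,
$\tr(S^2)\ge v_L(V)^2/q^2$.
\ed

\subsection{An energy estimate}\label{energy-sec}

Let $(Y,\Omega)$ be a compact connected K\"ahler manifold of dimension $n$, and set
$\mathsf V=\int_Y\Omega^n$. For a smooth real function $u$ we write $\Omega_u=\Omega+dd^cu$ and
$$E_\Omega(u)=\frac{1}{(n+1)\mathsf V}\sum_{k=0}^n\int_Yu\,\Omega_u^k\wedge\Omega^{n-k}.$$
We need to replace a given function by an $\Omega$-plurisubharmonic one lying below it, with a loss
of energy that does not involve second derivatives. The condition on $f$ in the next statement was
introduced by Dinh and Sibony \cite{DS}. The proof combines Berman's approximation of envelopes
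\cite{Berman} with the usual Cauchy--Schwarz estimates for the energy (cf.\ \cite{BBGZ}).

\begin{prop}\label{energy-prop}
Let $f$ be a smooth real function on $Y$, and let $R$ be a smooth closed $(1,1)$-form with
$df\wedge d^cf\le R$. Set $m=\mathsf V^{-1}\int_YR\wedge\Omega^{n-1}$. Then for every $\eps>0$ there
exists a smooth function $u$ such that $\Omega_u>0$, $u\le f+\eps$ and
$$E_\Omega(u)\ge\frac{1}{\mathsf V}\int_Yf\,\Omega^n-\frac{n^2}{2}\,m.$$
\end{prop}

\Pf . By the theorem of Aubin and Yau (see \cite{Aubin,Yau}), for every $\beta>0$ there is a unique
smooth function $u$ such that $\Omega_u>0$ and
\begin{equation}\label{MA-eq}
\Omega_u^n=\exp(\beta(u-f))\,\Omega^n.
\end{equation}
Choose $c$ with $\Omega_f\le c\,\Omega$. At a point where $u-f$ is maximal we have
$\Omega_u\le\Omega_f$, so $\beta(u-f)\le n\log c$ on all of $Y$. Thus, $u\le f+\eps$ for large $\beta$.
The density in \eqref{MA-eq} has mean value $1$, so Jensen's inequality for $z\log z$ gives
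\begin{equation}\label{jensen-eq}
\int_Y(u-f)\,\Omega_u^n\ge 0.
\end{equation}

For $0\le j\le n-1$ set
$$\Xi_j=\mathsf V^{-1}\,\Omega_u^j\wedge\Omega^{n-1-j},\qquad a_j=\int_Ydu\wedge d^cu\wedge\Xi_j\ge 0.$$
Integrating by parts we get
$\mathsf V^{-1}\int u\,(\Omega_u^k\wedge\Omega^{n-k}-\Omega_u^n)=\sum_{j\ge k}a_j$, and so
\begin{equation}\label{E-eq}
E_\Omega(u)=\frac1{\mathsf V}\int_Yu\,\Omega_u^n+\sum_{j=0}^{n-1}\frac{j+1}{n+1}\,a_j.
\end{equation}
Since $R$ is closed, $\int df\wedge d^cf\wedge\Xi_j\le\int R\wedge\Xi_j=m$. Hence, by the
Cauchy--Schwarz inequality,
\begin{equation}\label{CS-eq}
\frac1{\mathsf V}\int_Yf\,(\Omega^n-\Omega_u^n)=\sum_j\int_Ydf\wedge d^cu\wedge\Xi_j\le\sum_j\sqrt{ma_j}.
\end{equation}
Combining \eqref{jensen-eq}, \eqref{E-eq} and \eqref{CS-eq} we obtain
$$E_\Omega(u)-\frac1{\mathsf V}\int_Yf\,\Omega^n\ge\sum_{j=0}^{n-1}\Bigl(\frac{j+1}{n+1}a_j-\sqrt{ma_j}\Bigr)
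\ge-\frac m4\sum_{j=0}^{n-1}\frac{n+1}{j+1}\ge-\frac{n^2}{2}m.$$
\ed

\subsection{Zhang's inequalities}\label{height-sec}

Let $Y$ be a smooth geometrically irreducible projective variety of dimension $n$ over a number field
$K$. We write $\av_\si$ for the average over the embeddings $\si:K\to\C$. Let $\ov M$ be an ample
$\Q$-line bundle on $Y$ with a semipositive adelic metric in the sense of \cite{Zhang-small}. It defines
a height function $h_{\ov M}$ on $Y(\Qb)$ and the number
$$h_{\ov M}(Y)=\frac{\ov M^{\,n+1}}{(n+1)\,[K:\Q]\,(M^n)}.$$
A sequence in $Y(\Qb)$ is {\it generic} if every proper closed subset contains only finitely many of its
terms. By \cite[Thm.\ 1.10]{Zhang-small}, for every generic sequence $(y_k)$ one has
\begin{equation}\label{zhang-eq}
\inf_{y\in Y(\Qb)}h_{\ov M}(y)\le h_{\ov M}(Y)\le\liminf_{k\to\infty}h_{\ov M}(y_k).
\end{equation}

Assume that the archimedean metrics are smooth, with K\"ahler curvature forms $\Omega_\si$. Let $u$ be a
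smooth function on $\coprod_\si Y_\si$, invariant under complex conjugation, such that
$\Omega_\si+dd^cu>0$. Multiplying the archimedean metrics by $\exp(-u)$ we get another semipositive
adelic metric $\ov M(u)$. It follows from the definitions that
\begin{equation}\label{twist-eq}
h_{\ov M(u)}(y)=h_{\ov M}(y)+u[y],\qquad h_{\ov M(u)}(Y)=h_{\ov M}(Y)+\av_\si E_{\Omega_\si}(u),
\end{equation}
where $u[y]$ is the average of $u$ over the images of $y$ under all embeddings $K(y)\to\C$.

Recall also that a symmetric ample line bundle on an abelian variety has a canonical semipositive adelic
metric. Its height function is the N\'eron--Tate height, and its curvature forms are translation
invariant (see \cite[Sec.\ 2]{Zhang-small}).

\section{Lower bounds for the essential minimum}\label{main-sec}

In this section we set $Y=X\times X$ and $n=2d$. We choose a number field $K$ over which $A$, $V$,
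the map $X\to V$ and a symmetric representative of $L$ are defined. The objects of Sections
\ref{gauss-sec} and \ref{test-sec} are then defined for every embedding $\si:K\to\C$, compatibly with
complex conjugation.

\subsection{A pencil of polarizations}

Let $p_1,p_2:Y\to A$ be the maps induced by the projections. For rational $t\in[0,1]$ consider the nef
class
$$M_t=(1-t)(p_1^*L+p_2^*L)+t\,(p_1-p_2)^*L.$$
We equip it with the semipositive adelic metric induced by the canonical metric of $L$, and denote by
$\Omega_t$ its curvature form on $Y_\si$. The parallelogram law gives
\begin{equation}\label{ht-eq}
0\le h_{\ov M_t}(x,y)\le 2\hh_L(x)+2\hh_L(y).
\end{equation}
For $s\in[0,1]$ we define a function on $Y_\si$ by
$$\rho_s(x,y)=\det(1-s\,\Pi_x\Pi_y)=\prod_{j=1}^d(1-sc_j),$$
where the $c_j$ are as in the proof of Lemma \ref{test-lem}. This is a polynomial in $s$ of degree at
most $d$, of the form $1-sF+O(s^2)$, and $(1-s)^d\le\rho_s\le 1$.

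\begin{lem}\label{pencil-lem}
The probability measure proportional to $\Omega_0^n$ is $\nu\otimes\nu$. For $t\in[0,1]$ one has
$$\Omega_t^n=\rho_{t^2}\,\Omega_0^n,\qquad
\int_{Y_\si}T\wedge\Omega_t^{n-1}\le d\,\ka^0_L(V)\cdot(M_0^n).$$
\end{lem}

\Pf . The first assertion is clear. By continuity, we can assume that $t<1$. Let $x$ and $y$ be points
where $X_\si\to A_\si$ is an immersion. In orthonormal bases of $\gamma(x)$ and $\gamma(y)$ the form
$\Omega_t$ has the matrix
$$B=\left(\begin{matrix}1&-tD^*\\ -tD&1\end{matrix}\right),$$
where $D:\gamma(x)\to\gamma(y)$ is the restriction of $\Pi_y$. Both $D^*D$ and $DD^*$ have eigenvalues
$c_1,\ldots,c_d$. Hence, $\det B=\rho_{t^2}$, and the diagonal blocks of $\det B\cdot B^{-1}$ are
$$\rho_{t^2}(1-t^2D^*D)^{-1}\le 1,\qquad\rho_{t^2}(1-t^2DD^*)^{-1}\le 1.$$
The matrix $B'$ of $T$ is block diagonal and semipositive. Therefore,
$$nT\wedge\Omega_t^{n-1}=\det B\cdot\tr(B'B^{-1})\,\Omega_0^n\le\tr(B')\,\Omega_0^n=nT\wedge\Omega_0^{n-1}.$$
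Finally,
$$\frac{\int T\wedge\Omega_0^{n-1}}{\int\Omega_0^n}=
\frac{2d\binom{2d-1}{d-1}(G\cdot L^{d-1})(L^d\cdot X)}{\binom{2d}{d}(L^d\cdot X)^2}=d\,\ka^0_L(V).$$
\ed

\subsection{Comparison of the measures}

\begin{prop}\label{compare-prop}
There exists a real number $\theta$ such that for all $s\in[0,1]$
$$\Bigl(\av_\si\iint(F-\theta)\,\rho_s\,d\nu\,d\nu\Bigr)^2\le 32\,d^3\,\mu_L(V)\,\ka^0_L(V).$$
\end{prop}

\Pf . Set $\mu=\mu_L(V)$. For every $r>\mu$ the points of $Y$ with both coordinates of height at most $r$
are Zariski dense, and $Y$ has countably many closed subsets. Thus, by \eqref{ht-eq}, there is a generic
sequence $(y_k)$ in $Y$ such that
$$\limsup_kh_{\ov M_t}(y_k)\le 4\mu\qquad\text{for all }t.$$
Passing to a subsequence we can assume that $F[y_k]$ converges. We define $\theta$ to be the limit.

Let $\ov H$ be the hyperplane bundle of a projective embedding of $Y$, with the standard metrics at
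finite places and the Fubini--Study metrics at infinite places. Then $h_{\ov H}\ge 0$. The class $M_0$
is big, so $cM_0-H$ is effective for some $c>0$. Outside its support we have
$h_{\ov H}\le c\,h_{\ov M_0}+O(1)$. Hence, $h_{\ov H}(y_k)\le c'$ for a constant $c'$.

Fix a rational $t\in[0,1)$, a real number $a$ and a rational $\eps>0$. The class
$\ov M=\ov M_t+\eps\ov H$ is ample, its curvature forms $\Omega$ are K\"ahler, and $h_{\ov M}(Y)\ge 0$
by the first inequality in \eqref{zhang-eq}. On each $Y_\si$ we apply Proposition \ref{energy-prop} to
$f=aF$ and $R=a^2T$, which is allowed by Lemma \ref{test-lem}(ii). If we use the same $\beta$ for all
$\si$ then the resulting function $u$ is invariant under complex conjugation, since the solution of
\eqref{MA-eq} is unique. Now the second inequality in \eqref{zhang-eq} for $\ov M(u)$, together with
\eqref{twist-eq} and the bound $u\le aF+\eps$, gives
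$$4\mu+\eps c'+a\theta+\eps\ge\av_\si E_\Omega(u)\ge
\frac{1}{(M^n)}\av_\si\Bigl(a\int F\,\Omega^n-2d^2a^2\int T\wedge\Omega^{n-1}\Bigr).$$
Set $s=t^2$ and $z=(M_t^n)/(M_0^n)$. By Lemma \ref{pencil-lem}, we have $z=\iint\rho_s\,d\nu\,d\nu$ for
every $\si$, so $0<z\le 1$. Let us pass to the limit as $\eps\to 0$, multiply by $z$ and use Lemma
\ref{pencil-lem} again. We get
$$a\cdot\av_\si\iint(F-\theta)\,\rho_s\,d\nu\,d\nu\le 4\mu+2d^3\ka^0_L(V)\,a^2.$$
This holds for all real $a$, which implies the required inequality for $s=t^2$. Such $s$ are dense in
$[0,1]$, and the general case follows by continuity.
\ed

\begin{thm}\label{fourth-thm}
One has
$$v_L(V)^4\le 288\,d^7q^4\,\mu_L(V)\,\ka^0_L(V).$$
\end{thm}

\Pf . Set $b=(32\,d^3\mu_L(V)\ka^0_L(V))^{1/2}$ and
$$Q(s)=\av_\si\iint(F-\theta)\,\rho_s\,d\nu\,d\nu.$$
This is a polynomial of degree at most $d$, and $|Q|\le b$ on $[0,1]$ by Proposition
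\ref{compare-prop}. Hence, $|Q'(0)|\le 2d^2b$ by Markov's inequality. The mean value $\tr(e^2)\le d$ of
$F$ does not depend on $\si$ (see Lemma \ref{e-lem}(ii)). Since $\rho_s=1-sF+O(s^2)$, we have
$$Q(0)=\tr(e^2)-\theta,\qquad Q'(0)=\theta\tr(e^2)-\av_\si\iint F^2d\nu\,d\nu.$$
Using Lemma \ref{test-lem}(iii) we deduce
$$\frac{v_L(V)^2}{q^2}\le\av_\si\iint\bigl(F-\tr(e^2)\bigr)^2d\nu\,d\nu=-Q'(0)-\tr(e^2)\,Q(0)\le 3d^2b.$$
It remains to take squares.
\ed

\subsection{Change of polarization}

If the variance is small then $V$ is almost parallel to a fixed subspace of $W$. In this case we
stretch the polarization in the transversal directions.

\begin{prop}\label{stretch-prop}
Assume that $v=v_L(V)$ satisfies $0<v<1/4$. Then there exists an ample class $L'\in\NS(A)_\Q$ such that
$$\mu_{L'}(V)\le\frac{5}{4v}\,\mu_L(V),\qquad\ka^0_{L'}(V)\le 8\,\ka^0_L(V),\qquad v_{L'}(V)\ge\frac18.$$
\end{prop}

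\Pf . By Lemma \ref{e-lem}(ii), the element $b=1+v^{-1}(1-e)$ of $\End(A)_\Q$ is Rosati invariant. Let
$L'$ be the class of $\om'=\om_b$. Since $1\le b\le 1+v^{-1}$, the classes $N=L'-L$ and
$(1+v^{-1})L-L'$ are nef. This gives the first inequality.

All intersection numbers below are taken on $X$. We have $\tr((b-1)e)=1$, so by \eqref{trace-eq},
$$(N\cdot L^{d-1})=(L^d)/d.$$
Hence, the Khovanskii--Teissier inequalities (see \cite[Sec.\ 1.6]{Laz}) give
\begin{equation}\label{vol-eq}
(L^d)\le(L'^d)\le(1+1/d)^d(L^d)\le 3(L^d).
\end{equation}
Set $s_j=(G\cdot L'^j\cdot L^{d-1-j})$. For the second inequality it is enough to show that
$s_{d-1}\le 8s_0$, so we can assume that $d\ge 2$. By the Hodge index theorem, the form
$(\alpha\cdot\alpha'\cdot L^{d-2})$ is negative semidefinite on the orthogonal complement of $L$. Let us
apply the Cauchy--Schwarz inequality to the projections of $G$ and $N$ to this complement. Since $G$ and
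$N$ have nonnegative squares, we get
$$(G\cdot N\cdot L^{d-2})\le\frac{2(G\cdot L^{d-1})(N\cdot L^{d-1})}{(L^d)}=\frac2d\,s_0,$$
i.e., $s_1\le(1+2/d)s_0$. The sequence $(s_j)$ is positive and log-concave, so
$s_{d-1}\le(1+2/d)^{d-1}s_0\le 8s_0$.

Now let $e'$ and $\tau'$ be the analogs of $e$ and $\tau$ for $L'$. Then $\tau'=\tr(Pe')$ for a
projection $P$ of rank $g-d$ which is orthogonal for the metric of $L'$. The form associated with $P$ by
means of this metric is $\om_{bP}$, and it is semipositive. Applying \eqref{trace-eq} first for $L'$ and
then for $L$, and using $\om'\ge\om$ and \eqref{vol-eq}, we obtain
$$\tau'=\frac{d}{(L'^d)}\int\om_{bP}\wedge\om'^{\,d-1}\ge\frac{d}{3(L^d)}\int\om_{bP}\wedge\om^{d-1}
=\frac13\tr(P\cdot eb).$$
The operator $eb$ is hermitian for the metric of $L'$, since $e$ commutes with $b$. Therefore,
$\tr(P\cdot eb)$ is at least the sum of the $g-d$ smallest eigenvalues of $eb$. These eigenvalues are the
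numbers $\la_i+\la_i(1-\la_i)/v$. By Lemma \ref{e-lem}(iii), we have $0<\tau<1/4$ and $v\le 2\tau$.
Hence, the $i$th eigenvalue is at least
$$1-\tau\ge\frac34\quad\text{for }i\le d,\qquad\qquad
\frac{\la_i(1-\tau)}{2\tau}\ge\frac{3\la_i}{8\tau}\quad\text{for }i>d.$$
The numbers $3\la_i/(8\tau)$ with $i>d$ add up to $3/8$. Thus, the sum of any $g-d$ eigenvalues of $eb$
is at least $3/8$. We conclude that $v_{L'}(V)\ge\tau'\ge 1/8$.
\ed

\begin{thm}\label{main-thm}
Let $A$ be an abelian variety over $\Qb$, let $L\in\NS(A)_\Q$ be an ample class, and let $V\subset A$ be
a subvariety of dimension $d$ which is not a coset. Let $X\to V$ be a resolution of singularities, and
let $q$ be the dimension of the abelian subvariety generated by $V-V$. Then $v_L(V)$ and
$(K_X\cdot L^{d-1})$ are positive, and
$$\mu_L(V)\ge\frac{v_L(V)}{2^{24}d^7q^4}\cdot\frac{(L^d\cdot X)}{(K_X\cdot L^{d-1})}.$$
\end{thm}

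\Pf . The positivity was proved in Section \ref{gauss-sec}. In view of \eqref{kappa-eq}, it is enough to
show that $v=v_L(V)$ satisfies $v\le 2^{24}d^7q^4\mu_L(V)\ka^0_L(V)$. If $v\ge 1/4$ then $v\le 64v^4$, and
this follows from Theorem \ref{fourth-thm}. If $v<1/4$ then we apply Theorem \ref{fourth-thm} to the
class $L'$ of Proposition \ref{stretch-prop}. This gives
$$8^{-4}\le 288\,d^7q^4\cdot\frac{5}{4v}\,\mu_L(V)\cdot 8\,\ka^0_L(V),$$
and it remains to note that $8^4\cdot 2880<2^{24}$.
\ed

\subsection{Curves and sharpness}

For a curve $C\subset A$ we denote by $g_C$ its geometric genus. Let $\Delta_L(C)$ be the
self-intersection number of $(p_1-p_2)^*L$ on $C\times C$, i.e., the degree of the surface $C-C$ counted
with the degree of the difference map.

\begin{cor}\label{curve-cor}
For every curve $C\subset A$ with $g_C\ge 2$ one has
$$\mu_L(C)\ge\frac{1}{2^{26}q^4(g_C-1)}\cdot\frac{\Delta_L(C)}{(L\cdot C)}
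\ge\frac{1}{2^{26}g_C^5}\cdot\frac{\Delta_L(C)}{(L\cdot C)}.$$
\end{cor}

\Pf . For $d=1$ we have $\rho_1=1-F$, so Lemma \ref{pencil-lem} with $t=1$ gives
$\Delta_L(C)=2v_L(C)(L\cdot C)^2$. Also, $\deg K_X=2g_C-2$ and $q\le g_C$.
\ed

\begin{cor}\label{hyp-cor}
Assume that $A$ has dimension $g\ge 2$ and Picard number one. Then every curve $C\subset A$ satisfies
$$(L\cdot C)\le 9216\,g^4(g_C-1)\,\mu_L(C).$$
In particular, the curves in $A$ of bounded geometric genus and bounded essential minimum have bounded
degree.
\end{cor}

\Pf . By Lemma \ref{e-lem}(ii), we have $v_L(C)=1-1/g\ge 1/2$. Now apply Theorem \ref{fourth-thm} and
\eqref{kappa-eq}.
\ed

\begin{exs}\label{sharp-ex}
1. Assume that $V$ has trivial stabilizer. Then $V\to[m]V$ is birational for every $m\ge 1$. Since
$[m]^*L=m^2L$, we have
$$\mu_L([m]V)=m^2\mu_L(V),\qquad\ka_L([m]V)=m^{-2}\ka_L(V).$$
If $V_m$ is a component of $[m]^{-1}V$ then it has a resolution which is \'etale over $X$, and
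$$\mu_L(V_m)=m^{-2}\mu_L(V),\qquad\ka_L(V_m)=m^2\ka_L(V).$$
In both cases $q$ and the variance do not change. Thus, Theorem \ref{main-thm} gives the exact order of the
essential minimum in both families, and the exponent of $\ka_L$ in it can be neither increased nor
decreased.

\medskip

\noindent
2. Let $C\subset E_1\times E_2$ be a curve with $g_C\ge 2$ in a product of elliptic curves, and let $L_i$
be the pull-back of the class of a point on $E_i$. Set $L=mL_1+L_2$. Since $L_1$ is ample on $C$, the
height $\hh_{L_2}$ is bounded on the infinite set of points of $C$ lying over torsion points of $E_1$.
Hence, $\mu_L(C)$ stays bounded as $m\to\infty$. On the other hand, $1/\ka_L(C)$ has order $m$. The
classes $(p_1-p_2)^*L_i$ have square zero, so $\Delta_L(C)$ is a positive multiple of $m$, and $v_L(C)$
has order $1/m$. Thus, Theorem \ref{main-thm} again gives the exact order, and it would be false with
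$v_L(V)^c$ in place of $v_L(V)$ for any $c<1$.
\end{exs}

\section{Curves in their Jacobians}\label{jac-sec}

\subsection{The Zhang--Kawazumi invariant}

Let $C$ be a compact Riemann surface of genus $g\ge 2$. We apply the constructions of Sections
\ref{gauss-sec} and \ref{test-sec} to an Abel--Jacobi embedding of $C$ and to the principal polarization
$\Theta$. Explicitly, let $\alpha_1,\ldots,\alpha_g$ be a basis of holomorphic differentials, orthonormal
for the product $\frac i2\int\alpha\wedge\ov\alpha'$. Then
$$\nu=\frac{i}{2g}\sum_j\alpha_j\wedge\ov\alpha_j,\qquad
g\,\Pi_{jk}\,\nu=\frac i2\,\alpha_j\wedge\ov\alpha_k,\qquad e=\frac1g.$$
The Gauss map is the canonical map, so $\int_C\eta=2g-2$.

Let $\mathcal G(x,y)$ be the Arakelov--Green function, normalized by
$$dd^c_y\,\mathcal G(x,y)=\nu-\delta_x,\qquad\int_C\mathcal G(x,y)\,d\nu(y)=0.$$
It defines a metric on the line bundle of the diagonal of $C\times C$, with the curvature form
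$$\chi=p_1^*\nu+p_2^*\nu-\frac i2\sum_j\bigl(p_1^*\alpha_j\wedge p_2^*\ov\alpha_j
+p_2^*\alpha_j\wedge p_1^*\ov\alpha_j\bigr).$$
The invariant of Zhang and Kawazumi is given by
$$\varphi(C)=-\int_{C\times C}\mathcal G\,\chi^2$$
(see \cite[Sec.\ 2.5]{Zhang-GS}; the normalization in \cite{Kaw} differs by a constant factor).

\begin{thm}\label{phi-thm}
For every compact Riemann surface $C$ of genus $g\ge 2$ one has
$$\varphi(C)\ge\frac{g-1}{2}.$$
\end{thm}

\Pf . Expanding the square we find $\chi^2=2(1-g^2F)\,\nu\otimes\nu$. Let $f_a$ be the functions from
Lemma \ref{test-lem}(i), so that $F(x,y)=\sum_af_a(x)f_a(y)$. Consider the real $2$-forms of total mass
zero and their potentials
$$\psi_a=g\,(f_a-\tr(ae))\,\nu,\qquad U_a(y)=\int_C\mathcal G(x,y)\,\psi_a(x).$$
Then $dd^cU_a=-\psi_a$. Since $\mathcal G$ has zero mean in each variable, we get
\begin{equation}\label{phi-eq}
\varphi(C)=2\sum_a\int_CU_a\,\psi_a=2\sum_a\int_CdU_a\wedge d^cU_a.
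\end{equation}
On the other hand,
$$\sum_a\int_Cdf_a\wedge d^cU_a=\sum_a\int_Cf_a\,\psi_a=g\,(1-\tr(e^2))=g-1,$$
while by Lemma \ref{test-lem}(i),
$$\sum_a\int_Cdf_a\wedge d^cf_a=2\int_C\eta=4(g-1).$$
Thus, the Cauchy--Schwarz inequality gives $(g-1)^2\le 4(g-1)\cdot\varphi(C)/2$.
\ed

\begin{rem}
The linear order cannot be improved. Let $\nu_0$ be the hyperbolic area form on $C$, and let $\la$ be the
first positive eigenvalue of the hyperbolic Laplacian. Then \eqref{phi-eq} implies that
$$\varphi(C)\le\frac{4\pi}{\la}\sum_a\int_C\Bigl(\frac{\psi_a}{\nu_0}\Bigr)^2\nu_0
\le\frac{4\pi g}{\la}\cdot\sup_C\frac{g\nu}{\nu_0}.$$
By the mean value inequality, the supremum is bounded in terms of a lower bound for the injectivity
radius. Hence, $\varphi=O(g)$ for any sequence of unramified covers of a fixed curve with $\la$ bounded
away from zero, for example, for congruence covers of a compact Shimura curve.
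\end{rem}

\subsection{An absolute gap}

Now let $C$ be a smooth projective curve of genus $g\ge 2$ over $\Qb$. Choose a number field $K$ over
which it has a semistable model. We denote by $\om_{\rm ad}^2(C)$ the self-intersection number of the
admissible dualizing sheaf of \cite{Zhang-adm}, divided by $[K:\Q]$. We will use two known results.

First, Wilms \cite{Wilms} proved that
$$[K:\Q]\cdot\om_{\rm ad}^2(C)\ge\frac{g-1}{2g+1}
\Bigl(\sum_{\si:K\to\C}\varphi(C_\si)+\sum_{\mathfrak p}\varphi_{\mathfrak p}\log N\mathfrak p\Bigr),$$
where $\varphi_{\mathfrak p}$ is Zhang's invariant of the reduction graph at a finite place $\mathfrak p$.
The numbers $\varphi_{\mathfrak p}$ are nonnegative by a theorem of Cinkir \cite{Cinkir}.

Secondly, let $C$ be embedded into its Jacobian by means of any divisor of degree one. Then by
\cite[Thm.\ 5.6]{Zhang-adm}, the essential minimum of the quadratic form $2\hh_\Theta$ on $C$ is at least
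$\om_{\rm ad}^2(C)/(4g-4)$.

\begin{thm}\label{jac-thm}
For every smooth projective curve $C$ of genus $g\ge 2$ over $\Qb$ and every Abel--Jacobi embedding of $C$
one has
$$\om_{\rm ad}^2(C)\ge\frac{(g-1)^2}{4g+2},\qquad\mu_\Theta(C)\ge\frac{g-1}{16(2g+1)}\ge\frac1{80}.$$
Furthermore, only finitely many points of $C(\Qb)$ have height $\hh_\Theta<1/80$.
\end{thm}

\Pf . The inequalities follow by combining Theorem \ref{phi-thm} with the two results above. For the last
assertion we need the strict inequality $\mu_\Theta(C)>1/80$, which is clear for $g\ge 3$. A curve of genus
$2$ is hyperelliptic, and for hyperelliptic curves the inequality of Wilms becomes an equality when its
coefficient is doubled (see \cite[Cor.\ 1.3.3]{Zhang-GS}). Hence, $\mu_\Theta(C)\ge 1/40$ for $g=2$.
\ed

\begin{rem}
In genus $2$ the above proof gives $\om_{\rm ad}^2(C)\ge 1/5$. This is close to the truth: for the curve
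$y^2+y=x^5$, which has potentially good reduction everywhere, the self-intersection number is
$0.215\ldots$ (see \cite{BMM}).
\end{rem}

\end{document}
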